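# The Bateman–Horn conjecture in quasi-polynomially many variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the multivariate Bateman–Horn conjecture for every integer polynomial of degree $d\ge2$ whose leading form is nonsingular in at least $d^{10\log 2d}$ variables. We also prove the analogous statement for systems. Previous results for polynomials of no special shape required exponentially many variables. We deduce this from a stronger theorem: the distribution of the values of such a polynomial agrees with the Hardy–Littlewood prediction in total variation, with a power saving. Further consequences include Chowla's conjecture for these polynomials, the integral Hasse principle for almost all integers, and the smooth Hasse principle for hypersurfaces $F(x)=G(y)$. The proof replaces Weyl differencing by an interpolation argument that ends after $O(\log d)$ steps.

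## 1. Introduction

Write $P^\sharp$ for the leading form of a nonconstant polynomial $P\in\mathbb Z[x_1,\dots,x_n]$. For a system $P=(P_i)$ of such polynomials, put
$$V(P)=\{x\in\mathbb C^n:\text{the vectors }\nabla P_i^\sharp(x)\text{ are linearly dependent}\},\qquad B(P)=n-\dim V(P),$$
with the convention $\dim\emptyset=0$. A nonsingular form has $B=n$. If $r$ leading forms define a smooth complete intersection, then $B\ge n-r$.

### Previous results

The multivariate Bateman–Horn conjecture ([BH], [DS1, Appendix A]) is known for various polynomials with special structure. These include systems of linear forms, polynomials related to norm forms, and the determinants and Pfaffians of Kotsovolis and Woo [KW]. See [AW, §1] for a recent survey.

For a general polynomial $F$ of degree $d$, the known results need exponentially many variables.

* Birch [Bi] proved the Hardy–Littlewood asymptotic for forms with $B(F)>(d-1)2^d$. Browning and Prendiville [BPr] improved the lower order terms of this condition.
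* Diao and Wurzinger [DW] recently proved the smooth Hasse principle for forms with $B(F)\ge 2^{d+1}-3$.
* Destagnol and Sofos [DS1] proved the Bateman–Horn conjecture when $B(F)\ge\max\{4,(d-1)2^{d-1}+1\}$. They found the density of squarefree values when $B(F)>\max\{1,\frac13(d-1)2^d\}$. In [DS2] they treat more general arithmetic functions, again by Birch's method.

Over $\mathbb F_q(t)$, with $q$ large and characteristic greater than $d$, Hase-Liu [HL] has shown that quadratically many variables suffice in Birch's theorem. His method is geometric and specific to function fields.

### New results

Let $F=(F_1,\dots,F_r)$ be polynomials in $\mathbb Z[x_1,\dots,x_n]$ of degrees $2\le d_i\le d$. Our only hypothesis is
$$B(F)\ \ge\ d^{\,10\log(2rd)},\tag{H}$$
where $\log$ is the natural logarithm. Throughout, $T\ge2$ and $K\subset[-T,T]^n$ is a convex set. All estimates are uniform in $K$.

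**Theorem 1.1 (Bateman–Horn).** *Assume (H). For every $A>0$,*
$$\#\{x\in K\cap\mathbb Z^n:\ F_1(x),\dots,F_r(x)\text{ all prime}\}=\prod_p\beta_p\int_{\substack{x\in K\\ \text{all }F_i(x)\ge2}}\frac{dx}{\prod_i\log F_i(x)}+O\Big(\frac{T^n}{(\log T)^A}\Big),$$
*where $\beta_p=(1-1/p)^{-r}p^{-n}\#\{x\in\mathbb F_p^n:F_1(x)\cdots F_r(x)\neq0\}$. The product converges absolutely.*

In particular, suppose that $F_1\cdots F_r$ has no fixed prime divisor and that the leading forms are simultaneously positive somewhere. Then the $F_i$ are simultaneously prime infinitely often.

Theorem 1.1 follows from a description of the whole value distribution. For $m\in\mathbb Z^r$ let
$$R_K(m)=\#\{x\in K\cap\mathbb Z^n:F(x)=m\},\qquad J_K(m)=\operatorname{vol}\{x\in K:F(x)\in m+[0,1)^r\},$$
$$\sigma_p(m)=\lim_{j\to\infty}p^{-j(n-r)}\#\{x\bmod p^j:F(x)\equiv m\},\qquad \mathfrak S(m)=\prod_p\sigma_p(m).$$

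**Theorem 1.2.** *Assume (H). The product $\mathfrak S(m)$ converges absolutely and is bounded in $m$. There is $c>0$ such that*
$$\sum_{m\in\mathbb Z^r}\big|R_K(m)-\mathfrak S(m)J_K(m)\big|\ll T^{n-c}.$$

In the following corollaries, (H) is taken with $r=1$.

**Corollary 1.3.** *Assume (H), and let $f$ be the Möbius or Liouville function. For every $A>0$,*
$$\sum_{x\in K\cap\mathbb Z^n}f(|F(x)|)\ll T^n(\log T)^{-A},$$
*where $f(0)=0$. The number of $x\in K\cap\mathbb Z^n$ with $F(x)$ squarefree is*
$$\operatorname{vol}(K)\prod_p\big(1-p^{-2n}\#\{x\bmod p^2:p^2\mid F(x)\}\big)+o(T^n).$$

**Corollary 1.4.** *Assume (H), and suppose that $F^\sharp$ takes a positive value. For some $c>0$, all but $O(X^{1-c})$ of the integers $1\le m\le X$ that lie in $F(\mathbb Z_p^n)$ for every $p$ lie in $F(\mathbb Z^n)$.*

**Corollary 1.5.** *Let $F(x)$ and $G(y)$ be forms of degree $d$ in disjoint sets of variables, each satisfying (H). The smooth locus of the projective hypersurface $F(x)=G(y)$ satisfies the Hasse principle and weak approximation.*

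The improvement is in the order of growth of the threshold, from $2^{d+o(d)}$ to $\exp(O(\log^2d))$. The constant $10$ is not optimised. For $r=1$ the threshold is below $2^d$ once $d\ge700$, and for small $d$ the earlier results are stronger. Theorem 1.2 allows a sparse set of exceptional $m$, so it does not give the Hasse principle for a general equation $F=0$. The determinant has a very large singular locus, so the results of [KW] are complementary to ours.

### The method

The main task is to show that the values of $F$ do not concentrate on a small set. If they did, so would the Taylor coefficients of $F$ along a line, because a polynomial of degree less than $L$ is determined by $L$ of its values.

In §2 we make this quantitative, one base-$T$ digit at a time, and iterate. Each step multiplies the number of polynomials by at most $d$. It also multiplies a normalised measure of concentration by at least $3/2$. That measure is at most $1$, so the process ends after $O(\log rd)$ steps. This is the new ingredient. The idea of counting lines by their values at a few points is familiar from arithmetic approaches to the Kakeya problem [KT].

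It follows that the restriction of $F$ to a random line in a suitable fixed direction behaves roughly like a polynomial with random coefficients. In §4 we exploit this by a variance calculation, in the spirit of work on the Bateman–Horn conjecture on average [SS, BST].

**Notation.** We write $e(z)=e^{2\pi iz}$, and $\|z\|$ for the distance from $z$ to $\mathbb Z$. The letter $c$ denotes a positive constant that may change from line to line. Constants may depend on the polynomials and on fixed parameters such as $A$. We may assume that $T$ is a large integer. We use the standard fact that, for a nonzero real polynomial $M$ and a bounded set $U$,
$$\operatorname{vol}\{u\in U:|M(u)|\le\rho\}\ll\rho^c.\tag{1}$$

## 2. Non-concentration of values

In this section $P=(P_i)$ is any finite system of integer polynomials, of degrees $d_i\ge1$. A *level vector* is a tuple of integers $\ell=(\ell_i)$ with $1\le\ell_i\le d_i$. Put $|\ell|=\sum_i\ell_i$ and $\ell\wedge j=(\min(\ell_i,j))_i$.

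### 2.1 Taylor systems

For $v\in\mathbb Z^n$, define integer polynomials $P_{ij}=\partial_v^jP_i/j!$, so that
$$P_i(x+tv)=\sum_jP_{ij}(x)t^j.$$
The *Taylor system* of $(P,\ell)$ in direction $v$ is
$$P'=(P_{ij})_{i,\ 0\le j<\ell_i},\qquad\text{with levels }\ \ell'_{ij}=\ell_i-j.$$

**Lemma 2.1.** *If $B(P)\ge1$, there is a nonzero $v\in\mathbb Z^n$ such that $\deg P_{ij}=d_i-j$ for all $j<\ell_i$, and $B(P')\ge B(P)-|\ell|$.*

*Proof.* Write $B=B(P)$. For nonzero $\lambda=(\lambda_{ij})\in\mathbb C^{|\ell|}$, let $Z_\lambda\subset\mathbb C^{2n}$ be the zero set of
$$G(x,v)=\sum_{i,j}\lambda_{ij}\,\partial_v^j\nabla P_i^\sharp(x).$$
We claim that $\dim Z_\lambda\le2n-B$.

Let $d'$ be the largest $d_i$ for which some $\lambda_{ij}\ne0$. If $d'=1$, then $G$ is a constant vector. It is nonzero because $B\ge1$, so $Z_\lambda$ is empty.

Otherwise, let $G_0$ be the sum of the terms with $d_i=d'$. This is the homogeneous part of $G$ of degree $d'-1$ in $(x,v)$. Euler's identity gives
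$$G_0(x,sx)=\sum_{d_i=d'}a_i(s)\nabla P_i^\sharp(x),\qquad a_i(s)=\sum_j\lambda_{ij}\frac{(d'-1)!}{(d'-1-j)!}s^j.$$
Choose $s\in\mathbb C$ with some $a_i(s)\ne0$. The cone $\{G_0=0\}$ then meets the subspace $\{v=sx\}$, which has codimension $n$, in dimension at most $n-B$. So the cone has dimension at most $2n-B$. It contains the cone at infinity of $Z_\lambda$, which proves the claim.

Consequently $\{(x,v,[\lambda]):(x,v)\in Z_\lambda\}$ has dimension at most $2n-B+|\ell|-1$. For $v$ in a nonempty Zariski open set, its fibre over $v$ has dimension at most $n-B+|\ell|-1$. Choose an integer vector $v$ in this open set with $P_i^\sharp(v)\ne0$ for all $i$. Then $P_{ij}^\sharp=\partial_v^jP_i^\sharp/j!$, since this form does not vanish at $v$. The projection of the fibre to $x$-space is $V(P')$. ∎

### 2.2 Deficiency

For $x\in\mathbb Z^n\cap[-T,T]^n$ put
$$\pi_\ell(x)=\big(\lfloor P_i(x)/T^{d_i-\ell_i}\rfloor\big)_i .$$
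This records the leading $\ell_i$ digits of $P_i(x)$ in base $T$, and takes $O(T^{|\ell|})$ values. Since $T$ is an integer, $\pi_\ell(x)$ determines its *truncation* $\pi_{\ell\wedge j}(x)$.

Call $\Delta\ge0$ *admissible* for $(P,\ell)$ if there is $\eta>0$ such that, for all large integers $T$ and all $E\subset\mathbb Z^n\cap[-T,T]^n$,
$$|\pi_\ell(E)|\le T^{|\ell|-\Delta}\quad\Longrightarrow\quad|E|\le T^{n-\eta}.$$
The *deficiency* $\operatorname{def}(P,\ell)$ is the infimum of the admissible $\Delta$. Every larger number is admissible, and $0\le\operatorname{def}(P,\ell)\le|\ell|$.

A number $\Delta\ge0$ is inadmissible exactly when, along some sequence $T\to\infty$, there are sets $E$ with $|E|\ge T^{n-o(1)}$ and $|\pi_\ell(E)|\le T^{|\ell|-\Delta}$.

**Lemma 2.2.** *If $B(P)\ge1$ and all $\ell_i=1$, then $\operatorname{def}(P,\ell)=0$.*

*Proof.* Let $P$ consist of $s$ polynomials. Since $B(P)\ge1$, the Jacobian matrix of $P^\sharp$ has a nonzero $s\times s$ minor $M$.

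Suppose that $\Delta>0$ and $|\pi_\ell(E)|\le T^{s-\Delta}$. The set $\tilde E=T^{-1}(E+[0,1)^n)$ has volume $|E|/T^n$. For $u\in T^{-1}(x+[0,1)^n)$ we have $P^\sharp(u)=\pi_\ell(x)/T+O(1/T)$. So $P^\sharp(\tilde E)$ has volume $O(T^{-\Delta})$ in $\mathbb R^s$.

Fix the $n-s$ coordinates whose columns are not used in $M$. By Bézout's theorem, each point of $\mathbb R^s$ then has $O(1)$ preimages with $M\ne0$. Change of variables and (1) give
$$\operatorname{vol}\tilde E\ll\rho^c+\rho^{-1}T^{-\Delta}.$$
Taking $\rho=T^{-\Delta/2}$ shows that $\Delta$ is admissible. ∎

The next lemma is the key step.

**Lemma 2.3.** *Let $(P',\ell')$ be a Taylor system of $(P,\ell)$ as in Lemma 2.1. Put $L=\max_i\ell_i$, $D_0=0$, and $D_j=\operatorname{def}(P,\ell\wedge j)$ for $1\le j\le L$. Then*
$$\operatorname{def}(P',\ell')\ \ge\ \sum_{j=0}^{L-1}(D_L-D_j).$$

*Proof.* We may assume $D_L>0$. Fix $0<\varepsilon<D_L$. Along a sequence $T\to\infty$ there are sets $E$ with
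$$|E|\ge T^{n-o(1)},\qquad|\pi_\ell(E)|\le T^{|\ell|-D_L+\varepsilon}.$$
For $0\le j<L$ put
$$M_j=T^{\,|\ell|-|\ell\wedge j|-(D_L-D_j)+2\varepsilon}.$$

*Step 1: regularisation.* For $1\le j<L$, call a value of $\pi_{\ell\wedge j}$ *crowded* if it is the truncation of more than $M_j$ elements of $\pi_\ell(E)$. There are at most $T^{|\ell\wedge j|-D_j-\varepsilon}$ crowded values. Since $D_j+\varepsilon$ is admissible for $(P,\ell\wedge j)$, at most $T^{n-\eta}$ points have a crowded value, for some fixed $\eta>0$.

Delete these points from $E$, for every $j$. We still have $|E|\ge T^{n-o(1)}$. Moreover $|\pi_\ell(E)|\le M_0$, and each value of $\pi_{\ell\wedge j}$ is now the truncation of at most $M_j$ elements of $\pi_\ell(E)$.

*Step 2: collinear points.* Let $H=\lceil T^n|E|^{-1}\log T\rceil=T^{o(1)}$. Partition $\mathbb Z^n$ into arithmetic progressions of length $H$ and difference $v$. Only $O(T^n/H)=o(|E|)$ of them meet $[-T,T]^n$. Those containing fewer than $L$ points of $E$ therefore account for $o(|E|)$ points. Hence at least $|E|/2H$ progressions contain at least $L$ points of $E$.

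By the pigeonhole principle, there are integers $0=t_0<t_1<\dots<t_{L-1}<H$ such that
$$E'=\{x:\ x+t_av\in E\text{ for all }0\le a<L\}$$
satisfies $|E'|\ge|E|/2H^L\ge T^{n-o(1)}$.

*Step 3: interpolation.* For $x\in E'$, $1\le b\le d_i$ and $0\le t<H$, we have
$$P_i(x+tv)=\sum_{j<b}P_{ij}(x)t^j+O(T^{d_i-b+o(1)}).$$
The inverse of the Vandermonde matrix of $t_0,\dots,t_{b-1}$ has entries at most $T^{o(1)}$ in absolute value. Suppose that $x,x'\in E'$ satisfy
$$|P_i(x+t_av)-P_i(x'+t_av)|\le T^{d_i-b}\qquad(0\le a<b).$$
It follows that
$$|P_{ij}(x)-P_{ij}(x')|\le T^{d_i-b+o(1)}\qquad(0\le j<b),\tag{2}$$
$$|P_i(x+tv)-P_i(x'+tv)|\le T^{d_i-b+o(1)}\qquad(0\le t<H).\tag{3}$$

*Step 4: counting.* To $x\in E'$ attach the sequence $z_a=\pi_\ell(x+t_av)$, $0\le a<L$. There are at most $M_0$ choices for $z_0$.

Suppose that $z_0,\dots,z_{j-1}$ are given, with $j\ge1$. Apply (3) for each $i$ with $b=\min(\ell_i,j)$. It leaves $T^{o(1)}$ possibilities for $\pi_{\ell\wedge j}(x+t_jv)$. By Step 1 there are then at most $T^{o(1)}M_j$ choices for $z_j$.

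Now suppose that the whole sequence is given. By (2) with $b=\ell_i$, there are $T^{o(1)}$ possibilities for
$$\big(\lfloor P_{ij}(x)/T^{d_i-\ell_i}\rfloor\big)_{i,\ j<\ell_i}.$$
This vector is $\pi_{\ell'}(x)$ for the system $P'$, because $(d_i-j)-(\ell_i-j)=d_i-\ell_i$. Finally,
$$\sum_{j<L}(|\ell|-|\ell\wedge j|)=\sum_i\sum_{j<\ell_i}(\ell_i-j)=|\ell'|.$$
Therefore
$$|\pi_{\ell'}(E')|\le T^{o(1)}\prod_{j<L}M_j=T^{\,|\ell'|-\sum_j(D_L-D_j)+2L\varepsilon+o(1)}.$$
Since $|E'|\ge T^{n-o(1)}$, we get $\operatorname{def}(P',\ell')\ge\sum_j(D_L-D_j)-3L\varepsilon$. Let $\varepsilon\to0$. ∎

### 2.3 The iteration

**Proposition 2.4.** *Assume (H). Let $(P,\ell)$ be a Taylor system of $(F,(d_i))$ as in Lemma 2.1, so that $P=(F_{ij})_{j<d_i}$ and $\ell_{ij}=d_i-j$. Then $\operatorname{def}(P,\ell)<1/6$.*

*Proof.* Consider first any pair $(P,\ell)$ with $B(P)\ge1$ and positive deficiency. By Lemma 2.2 its top level $L$ is at least $2$. Define
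$$W(\ell)=\sum_i\frac{\ell_i(\ell_i+1)}2,\qquad\Phi(P,\ell)=\frac{\operatorname{def}(P,\ell)}{(L-1)W(\ell)}.$$
Since $\operatorname{def}(P,\ell)\le|\ell|\le W(\ell)$, we have $\Phi\le1$. We perform two operations.

*Truncation.* Choose $j\in\{2,\dots,L\}$ maximising $D_j/(j-1)$, and replace $\ell$ by $\ell\wedge j$. This does not decrease $\Phi$. Writing $L$ for the new top level, and using $D_1=0$, we now have
$$D_j\le\frac{j-1}{L-1}D_L\qquad(1\le j\le L).$$

*Passage to the Taylor system.* By Lemma 2.3,
$$\operatorname{def}(P',\ell')\ge LD_L-\frac{L-2}2D_L=\frac{L+2}2D_L.$$
On the other hand,
$$W(\ell')=\sum_i\frac{\ell_i(\ell_i+1)(\ell_i+2)}6\le\frac{L+2}3W(\ell).$$
The top level of $\ell'$ is still $L$. So the two operations together multiply $\Phi$ by at least $3/2$. They multiply $|\ell|$ by at most $d$, and they lower $B$ by at most $|\ell|$.

Now start with the pair in the proposition, and suppose that its deficiency is at least $1/6$. It satisfies
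$$|\ell|\le rd^2,\qquad B(P)\ge B(F)-rd,\qquad W(\ell)\le \tfrac16rd(d+1)(d+2).$$
Hence
$$\Phi\ge\frac1{r(d-1)d(d+1)(d+2)}\ge\frac2{3rd^4}.$$
Put $k=\lfloor\frac52\log(rd^4)\rfloor+2$. After $s\le k$ rounds we have
$$B\ge B(F)-r(d+d^2+\dots+d^{s+1})>B(F)-2rd^{k+1}\ge0,$$
because $2rd^{k+1}\le d^{\,10\log d+4\log r+4}\le d^{\,10\log(2rd)}$. So all $k$ rounds can be performed.

Since $\frac52\log\frac32>1$, we have $(3/2)^k>\frac32rd^4$. The final pair therefore has $\Phi>1$, a contradiction. ∎

## 3. Local estimates

From now on we assume (H) and write $B=B(F)$. Note that $B\ge(2rd)^6$.

### 3.1 The singular series

For $\xi\in(\mathbb Q/\mathbb Z)^r$ of order $q$, put
$$S(\xi)=q^{-n}\sum_{x\bmod q}e(\xi\cdot F(x)).$$
Weyl differencing gives too weak a bound for these sums in our range. For $r=1$, strong bounds are due to Nguyen [Ng]. We give a short proof of what we need for systems, using a determinant argument in the tradition of [BP, Co].

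Put $d_*=\sum_i(d_i-1)$.

**Lemma 3.1.** *The proportion of $x\bmod M$ at which all $r\times r$ minors of the Jacobian matrix of $F$ vanish modulo $M$ is $O(M^{-B/(2d_*)})$.*

*Proof.* The minors $G_k$ have degree at most $d_*$, and their homogeneous parts of degree $d_*$ cut out $V(F)$. Choose an injective linear map $U:\mathbb Z^B\to\mathbb Z^n$ whose complex image meets the cone $V(F)$ only at $0$. For any $x_0\in\mathbb Z^n$,
$$G_k(x_0+Uy)=g_k(y)+(\text{terms of degree}<d_*\text{ in }y).$$
The forms $g_k$ do not depend on $x_0$ and have no nontrivial common zero.

Let $H=\lceil M^{1/(2d_*)}\rceil$. Call $y\in\{1,\dots,H\}^B$ a *solution* if $M\mid G_k(x_0+Uy)$ for every $k$. We show that there are $O(1)$ solutions, uniformly in $x_0$. Averaging over $x_0\bmod M$ then proves the lemma.

By the Nullstellensatz, there are positive integers $a,D$ such that $a$ times any monomial of degree $D$ lies in the ideal $(g_k)\subset\mathbb Z[y]$. Apply this repeatedly to a monomial $y^\gamma$ of degree $h$. We get $a^by^\gamma\in(g_k)^b$, with homogeneous coefficients, for some integer $b$ satisfying
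$$\max(0,(h-D)/d_*)\le b\le h.$$
In this expression replace each $g_k(y)$ by $G_k(x_0+Uy)$. The result is an integer polynomial
$$Q_\gamma(y)=a^by^\gamma+(\text{terms of degree}<h)$$
whose value at every solution is divisible by $M^b$.

Suppose that $Y$ is a set of $Z$ solutions, where $Z$ is a large constant. Go through the monomials in order of increasing degree, keeping each one whose restriction to $Y$ is not in the span of the earlier ones. We obtain $Z$ monomials, each of degree less than $Z$. Let $\Sigma$ be the sum of their degrees. They are distinct, so $\Sigma>2DZ$ if $Z$ is large enough. The determinant of their values on $Y$ is a nonzero integer of size $O(H^\Sigma)$.

On $Y$, any polynomial of degree less than $h$ is a rational combination of the chosen monomials of degree less than $h$. So replacing each chosen $y^\gamma$ by $Q_\gamma$ only multiplies the determinant by a bounded power of $a$. By the divisibility property,
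$$M^{(\Sigma-DZ)/d_*}\ll H^\Sigma\ll M^{\Sigma/(2d_*)}.$$
Since $\Sigma>2DZ$, this forces $M\ll1$. Thus there are fewer than $Z$ solutions when $M$ is large, and trivially $O(1)$ otherwise. ∎

**Lemma 3.2.** *If $\xi$ has order $q$, then $S(\xi)\ll q^{-r-3}$.*

*Proof.* By the Chinese remainder theorem, it suffices to prove $S(\xi)\ll q^{-r-4}$ for prime powers $q=p^j$. Write $\xi=a/p^j$ with $a\not\equiv0\pmod p$.

For $j=1$ we use the following theorem of Deligne [De] and Katz [Ka]. If $g\in\mathbb F_p[x_1,\dots,x_n]$ has $2\le\deg g<p$, and the affine critical locus of its leading form has dimension $s$, then
$$\sum_{x\in\mathbb F_p^n}e(g(x)/p)\ll_{n,\deg g}p^{(n+s)/2}.$$
We may assume that $p$ is large. The critical locus of the leading form of $a\cdot F\bmod p$ then lies in the reduction of $V(F)$, which has dimension $n-B$. So $S(\xi)\ll p^{-B/2}$.

For $j\ge2$, put $b=\lfloor j/2\rfloor\ge j/3$. Replace $x$ by $x+p^{j-b}y$ and average over $y$. Only those $x$ with $\sum_ia_i\nabla F_i(x)\equiv0\pmod{p^b}$ survive. Some $a_i$ is a unit, so all maximal minors vanish modulo $p^b$ at such $x$. Lemma 3.1 gives $S(\xi)\ll p^{-jB/(6d_*)}$.

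Both bounds suffice, since $B\ge(2rd)^6\ge6rd(r+4)$. ∎

There are at most $q^r$ elements of order $q$. By orthogonality, $\sigma_p(m)$ is the sum of $S(\xi)e(-\xi\cdot m)$ over all $\xi$ of $p$-power order. Hence, uniformly in $m$,
$$\sigma_p(m)=1+O(p^{-3}),\qquad\mathfrak S(m)=\sum_{\operatorname{ord}\xi\le Q}S(\xi)e(-\xi\cdot m)+O(Q^{-2}),\qquad\mathfrak S(m)\ll1.\tag{4}$$

### 3.2 Smoothing

Put $N=T^{d_1+\dots+d_r}$. For $z\in\mathbb R^r$ write $z_T=(z_i/T^{d_i})_i$, and let $F_T(u)=F(Tu)_T$. The coefficients of $F_T$ differ from those of $F^\sharp$ by $O(1/T)$.

Given a smooth weight $w$ on $\mathbb R^n$, define
$$\nu(m)=T^{-n}\sum_{\substack{x\in\mathbb Z^n\\F(x)=m}}w(x/T),\qquad I(\beta)=\int w(u)e(\beta\cdot F_T(u))\,du,$$
$$\Psi(z)=\int_{\mathbb R^r}I(\beta)e(-\beta\cdot z)\,d\beta,\qquad\psi(m)=N^{-1}\Psi(m_T).$$
Norms of functions on $\mathbb Z^r$ refer to counting measure.

**Lemma 3.3.** *Let $T^{-1/(4r+4)}\le\rho\le1$. There is a smooth $w:\mathbb R^n\to[0,1]$, supported in $[-2,2]^n$, such that for all multi-indices $\gamma$ and all $A>0$,*
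$$\partial^\gamma w\ll_\gamma\rho^{-|\gamma|},\qquad I(\beta)\ll_A(1+\rho^2|\beta|)^{-A},\qquad\partial^\gamma\Psi\ll_\gamma\rho^{-2r-2|\gamma|},\tag{5}$$
$$\|\nu-T^{-n}R_K\|_1\ll\rho^c,\qquad\|\psi-T^{-n}J_K\|_1\ll\rho^c.\tag{6}$$

*Proof.* Choose a nonzero maximal minor of the Jacobian matrix of $F^\sharp$, and let $M_T$ be the corresponding minor for $F_T$. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Convolve $1_{K/T}$ with a standard mollifier of radius $\rho$, and multiply by $\chi(M_T/\rho)$. This defines $w$, and gives the first bound in (5).

On the support of $w$ we have $|M_T|\ge\rho$. Cramer's rule gives vector fields $X_i$ with $X_iF_{T,k}=\delta_{ik}$, whose coefficients are polynomials with bounded coefficients divided by $M_T$. Integrate by parts along the $X_i$ for which $|\beta_i|$ is largest. Each integration gains a factor $O(\rho^{-2}|\beta|^{-1})$. This proves the bound for $I$, and the bound for $\Psi$ follows.

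The functions $w$ and $1_{K/T}$ agree except within distance $\rho$ of the boundary of $K/T$, or where $|M_T|\le2\rho$. By convexity and (1), the $O(1/T)$-neighbourhood of the set where they differ has volume $O(\rho^c)$. This gives the first bound in (6), and also $\int|w-1_{K/T}|\ll\rho^c$.

Finally, $\Psi$ is the density of the pushforward of $w(u)\,du$ under $F_T$. So, up to a total error $O(\rho^c)$, the numbers $T^{-n}J_K(m)$ are the integrals of $\Psi$ over the cells $(m+[0,1)^r)_T$. Replacing these integrals by $\psi(m)$ costs $O(\rho^{-2r-2}/T)=O(\rho)$ in total. ∎

Fix a box $\mathcal B=\{m\in\mathbb Z^r:|m_i|\le CT^{d_i}\}$ containing the supports of $R_K$, $J_K$, $\nu$ and $\psi$. It has $O(N)$ points.

## 4. Proof of Theorem 1.2

Apply Lemma 3.3 with $\rho=T^{-\tau}$, where $0<\tau\le1/(4r+8)$ will be chosen at the end. Write $\hat f(\alpha)=\sum_mf(m)e(\alpha\cdot m)$. Define the major arcs
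$$\mathfrak M=\{\xi+\beta_T:\ \operatorname{ord}\xi\le T^{1/4},\ |\beta|_\infty\le T^{1/4}\}\subset(\mathbb R/\mathbb Z)^r.$$
The arcs around distinct $\xi$ are disjoint. Let $\Pi$ be the orthogonal projection of $\ell^2(\mathbb Z^r)$ onto the functions whose Fourier transform is supported on $\mathfrak M$.

### 4.1 The major arcs

Suppose that $q=\operatorname{ord}\xi\le T^{1/2}$ and $|\beta|_\infty\le2T^{1/4}$. The derivatives of order $k$ of $w(u)e(\beta\cdot F_T(u))$ are $O(T^{k/4})$, while $T/q\ge T^{1/2}$. Poisson summation in each residue class modulo $q$ therefore gives, for every $A$,
$$\hat\nu(\xi+\beta_T)=S(\xi)I(\beta)+O(T^{-A}).$$
Combining this with (4), (5) and Lemma 3.2, we obtain
$$\Pi\nu(m)=\mathfrak S(m)\psi(m)+O(N^{-1}\rho^{-2r}T^{-1/2}),\tag{7}$$
$$\int_{\mathfrak M-\mathfrak M}|\hat\nu(\alpha)|\,d\alpha\ll N^{-1}\rho^{-2r}.\tag{8}$$
Here $\mathfrak M-\mathfrak M$ is the set of differences. It remains to show that $\nu$ is close to $\Pi\nu$.

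### 4.2 Good and bad lines

Take $v$ and $P=(F_{ij})_{j<d_i}$ from Proposition 2.4, and put $\Lambda=\sum_i\sum_{j<d_i}(d_i-j)$. For this system $\pi_\ell=P$. Fix $\delta$ with $\operatorname{def}(P,\ell)<\delta<1/6$.

Shifting the variable of summation gives
$$\nu(m)=T^{-n-1}\sum_{z\in\mathbb Z^n}\sum_{t=1}^Tw\Big(\frac{z+tv}T\Big)1_{F(z+tv)=m}.\tag{9}$$
Only points $z$ in a box $[-C_1T,C_1T]^n$ contribute, where $C_1$ is a fixed integer.

Call a point $z$ of this box *bad* if more than $T^{n-\Lambda+\delta}$ points of the box share the value $P(z)$, and *good* otherwise. The bad points give $O(T^{\Lambda-\delta})$ values of $P$. Apply the definition of deficiency at scale $C_1T$, with an admissible number smaller than $\delta$. It shows that there are $O(T^{n-\eta})$ bad points, where $\eta>0$ does not depend on $\tau$.

Split (9) as $\nu=\nu_1+\nu_2$, where $\nu_1$ comes from the good $z$ and $\nu_2$ from the bad $z$. Then
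$$0\le\nu_2\le\nu,\qquad\|\nu_2\|_1\ll T^{-\eta}.\tag{10}$$

**Lemma 4.1.** $\|\Pi\nu_2\|_2\ll N^{-1/2}\rho^{-r}T^{-\eta/2}$.

*Proof.* Let $f=\Pi\nu_2$. By (8),
$$\sum_m\nu(m)|f(m)|^2\le\iint_{\mathfrak M\times\mathfrak M}|\hat f(\alpha)\hat f(\alpha')\hat\nu(\alpha-\alpha')|\,d\alpha\,d\alpha'\ll N^{-1}\rho^{-2r}\|f\|_2^2.$$
By Cauchy–Schwarz and (10),
$$\|f\|_2^2=\langle\nu_2,f\rangle\le\|\nu_2\|_1^{1/2}\Big(\sum_m\nu(m)|f(m)|^2\Big)^{1/2}\ll T^{-\eta/2}N^{-1/2}\rho^{-r}\|f\|_2.\qquad∎$$

### 4.3 The good lines on the minor arcs

**Lemma 4.2.** *For $\alpha\notin\mathfrak M$,*
$$\Theta(\alpha):=\frac1T\sum_{0\le h<T}\prod_{i=1}^r\min\big(1,(T^{d_i-1}\|h\alpha_i\|)^{-2}\big)\ll T^{-1/6}.$$

*Proof.* Put $\varepsilon_i=T^{13/12-d_i}$, and let $\mathcal H$ be the set of $0\le h<T$ with $\|h\alpha_i\|\le\varepsilon_i$ for every $i$. The other $h$ contribute at most $T^{-1/6}$. So it suffices to prove $|\mathcal H|\ll T^{5/6}$.

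This is clear unless two elements of $\mathcal H$ differ by some $1\le q\le T^{1/6}$. In that case $\alpha_i=a_i/q+\theta_i$ with $|\theta_i|\le2\varepsilon_i/q$ for every $i$. Since $\alpha\notin\mathfrak M$, some $i$ has $|\theta_i|>T^{1/4-d_i}$.

For $h\in\mathcal H$, the number $hq\theta_i$ is within $q\varepsilon_i\le1$ of an integer. There are $O(Tq|\theta_i|+1)$ possible integers, and each arises from $O(\varepsilon_i/|\theta_i|+1)$ values of $h$. Using $d_i\ge2$, we get
$$|\mathcal H|\ll Tq\varepsilon_i+\varepsilon_i/|\theta_i|+1\ll T^{1/4}+T^{5/6}.\qquad∎$$

**Lemma 4.3.** $\|(1-\Pi)\nu_1\|_2\ll N^{-1/2}\rho^{-n-1}T^{(\delta-1/6)/2}$.

*Proof.* By duality, it suffices to bound $\sum_m\nu_1(m)f(m)$ when $\|f\|_2=1$ and $\Pi f=0$.

The vectors $P(z)$ lie in a box $\mathcal C$ of integer vectors $b=(b_{ij})$ with $|b_{ij}|\ll T^{d_i-j}$. For $b\in\mathcal C$ and $\theta\in\mathbb R$ put
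$$b(t)=\Big(\sum_{j<d_i}b_{ij}t^j+F_i^\sharp(v)t^{d_i}\Big)_i,\qquad A_\theta(b)=\frac1T\sum_{t=1}^Te(\theta t)f(b(t)).$$
If $b=P(z)$, then $b(t)=F(z+tv)$.

By (5), the Fourier transform of $w$ has $L^1$ norm $O(\rho^{-n-1})$. Apply Fourier inversion to $w$ in (9), and then Cauchy–Schwarz in $z$. Each $b$ arises from at most $T^{n-\Lambda+\delta}$ good points, so
$$\Big|\sum_m\nu_1(m)f(m)\Big|\ll\rho^{-n-1}\sup_\theta T^{-n}\sum_{z\text{ good}}|A_\theta(P(z))|\ll\rho^{-n-1}\sup_\theta\Big(T^{\delta-\Lambda}\sum_{b\in\mathcal C}|A_\theta(b)|^2\Big)^{1/2}.\tag{11}$$

Write $b_0=(b_{i0})_i$ and $b_1=(b_{i1})_i$, and fix all $b_{ij}$ with $j\ge2$. Extend the sum over $b_0$ to all of $\mathbb Z^r$. Plancherel's theorem gives
$$\sum_{b_0}|A_\theta(b)|^2=\int|\hat f(\alpha)|^2\,\Big|\frac1T\sum_{t=1}^T\omega_t(\alpha)e(-t\alpha\cdot b_1)\Big|^2d\alpha,$$
where $|\omega_t(\alpha)|=1$ and $\omega_t$ does not depend on $b_1$.

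Majorise the range of each $b_{i1}$ by a Fejér weight of length $\asymp T^{d_i-1}$, expand the square, and sum over $b_1$. By Lemma 4.2,
$$\sum_{b_0,b_1}|A_\theta(b)|^2\ll T^{d_*}\int|\hat f(\alpha)|^2\Theta(\alpha)\,d\alpha\ll T^{d_*-1/6}.$$
There are $O(T^{\Lambda-d_*}/N)$ choices for the remaining $b_{ij}$. Hence $\sum_{b\in\mathcal C}|A_\theta(b)|^2\ll T^{\Lambda-1/6}/N$. Insert this in (11). ∎

### 4.4 Conclusion

We have
$$\nu-\Pi\nu=(1-\Pi)\nu_1+\nu_2-\Pi\nu_2.$$
By (10), Lemmas 4.1 and 4.3, and Cauchy–Schwarz on $\mathcal B$,
$$\sum_{m\in\mathcal B}|\nu(m)-\Pi\nu(m)|\ll\rho^{-n-1}T^{(\delta-1/6)/2}+\rho^{-r}T^{-\eta/2}.$$
Together with (6), (7) and $\mathfrak S\ll1$, this gives
$$T^{-n}\sum_m|R_K(m)-\mathfrak S(m)J_K(m)|\ll\rho^c+\rho^{-2r}T^{-1/2}+\rho^{-n-1}T^{(\delta-1/6)/2}+\rho^{-r}T^{-\eta/2}.$$
Since $\delta<1/6$, every term is a negative power of $T$ when $\tau$ is small enough. This proves Theorem 1.2. ∎

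## 5. Applications

By Theorem 1.2 and (4), every bounded $f:\mathbb Z^r\to\mathbb C$ satisfies
$$\sum_{x\in K\cap\mathbb Z^n}f(F(x))=\sum_{\operatorname{ord}\xi\le(\log T)^A}S(\xi)\sum_mf(m)e(-\xi\cdot m)J_K(m)+O\Big(\frac{T^n}{(\log T)^A}\Big).\tag{12}$$

**Lemma 5.1.** *Suppose that $g:\mathbb Z^r\to\mathbb C$ satisfies $g\ll1$, and that $|\sum_{m\in\mathcal I}g(m)|\le\varepsilon N$ for every box $\mathcal I\subset\mathcal B$. Then*
$$\sum_mg(m)J_K(m)\ll T^n(\varepsilon+1/T)^c.$$

*Proof.* We may assume $\varepsilon+1/T\le1$. Apply Lemma 3.3 with $\rho=(\varepsilon+1/T)^{1/(4r+4)}$. Replacing $T^{-n}J_K$ by $\psi$ costs $O(\rho^c)$. Partial summation in each coordinate and (5) give $\sum_m g(m)\psi(m)\ll\rho^{-4r}\varepsilon\le\rho^4$. ∎

### Proof of Theorem 1.1

In (12), let $f$ be the indicator function of the $r$-tuples of primes. Let $q_i$ be the order of $\xi_i$, and put $\kappa(\xi)=\prod_i\mu(q_i)/\varphi(q_i)$. Consider
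$$g(m)=f(m)e(-\xi\cdot m)-\kappa(\xi)\prod_i\frac{1_{m_i\ge2}}{\log m_i}.$$
By the Siegel–Walfisz theorem, $g$ satisfies the hypothesis of Lemma 5.1 with $\varepsilon\ll(\log T)^{-A'}$ for every $A'$. Apply that lemma, and complete the sum over $\xi$ using Lemma 3.2. The prime count equals
$$\Big(\sum_\xi S(\xi)\kappa(\xi)\Big)\int_{\substack{x\in K\\\text{all }F_i(x)\ge2}}\frac{dx}{\prod_i\log\lfloor F_i(x)\rfloor}+O\Big(\frac{T^n}{(\log T)^A}\Big).$$
By (1), the region where some $|F_i(x)|\le T$ has volume $O(T^{n-c})$. So we may remove the floor functions.

The sum over $\xi$ converges absolutely and factors over primes. Only $\xi$ of squarefree order contribute. The factor at $p$ is
$$p^{-n}\sum_{x\bmod p}\prod_i\Big(1-\frac1{p-1}\sum_{a=1}^{p-1}e(aF_i(x)/p)\Big)=p^{-n}\sum_{x\bmod p}\prod_i\frac{p}{p-1}1_{p\nmid F_i(x)}=\beta_p.\qquad∎$$

### Proof of Corollary 1.3

The first assertion follows in the same way from (12), Lemma 5.1, and the Siegel–Walfisz theorem for the Möbius and Liouville functions.

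For the second, fix $z$, and let $g(m)$ indicate that $p^2\mid m$ for some prime $p>z$. Then $\sum_{m\in\mathcal B}g(m)\ll N/z+1$. By Theorem 1.2, Lemma 5.1 and $\mathfrak S\ll1$,
$$\sum_{x\in K\cap\mathbb Z^n}g(F(x))\ll T^n(z^{-c}+T^{-c}).$$
The conditions $p^2\nmid F(x)$ for $p\le z$ are congruence conditions to a fixed modulus. The number of $x\in K\cap\mathbb Z^n$ satisfying them is $\operatorname{vol}(K)$ times the truncated Euler product, plus $O_z(T^{n-1})$. Let $T\to\infty$, and then $z\to\infty$. ∎

### Two local lower bounds

We use two consequences of the implicit function theorem, for a single polynomial $F$ of degree $d$.

**(a)** Suppose that $x\in\mathbb Z_p^n$, that some $\partial_iF(x)$ has valuation $k<\infty$, and that $m\equiv F(x)\pmod{p^{2k+1}}$. Then
$$\sigma_p(m)\ge p^{-(n-1)(2k+1)}.$$
Indeed, the other $n-1$ coordinates may vary freely in their classes modulo $p^{2k+1}$, and Hensel's lemma solves for the $i$-th.

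**(b)** Suppose that $F^\sharp(u)\ne0$, so that $\nabla F^\sharp(u)\neq0$ by Euler's identity. Fix $\varepsilon>0$. There is $\varepsilon'>0$ with the following property for large $T$. If $K$ contains the ball of radius $\varepsilon T$ about $Tu$, then
$$J_K(m)\gg T^{n-d}\qquad\text{whenever }|m-F^\sharp(u)T^d|\le\varepsilon'T^d.$$

### Proof of Corollary 1.4

We may take $d=\deg F$, and it suffices to treat $X/2<m\le X$. Take $T=C_2X^{1/d}$ with $C_2$ large, and $K=[-T,T]^n$. Apply (b) along a compact segment of a ray on which $F^\sharp>0$. It gives $J_K(m)\gg T^{n-d}$ for all these $m$.

The polynomial $F$ has finitely many complex critical values. By the Nullstellensatz there is a nonconstant $h\in\mathbb Z[t]$ with
$$h(F)\in(\partial_1F,\dots,\partial_nF)\subset\mathbb Z[x].$$
If $m\in F(\mathbb Z_p^n)$ and $h(m)\ne0$, then (a) applies with $k\le v_p(h(m))$. By (4), there is $p_0$ such that $\prod_{p>p_0}\sigma_p(m)\ge1/2$ for all $m$. Hence every locally represented $m$ satisfies
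$$\mathfrak S(m)\gg\prod_{p\le p_0}|h(m)|_p^{2n}.$$

If $p^k\mid h(m)$, then $m$ is within $p$-adic distance $O(p^{-k/\deg h})$ of a root of $h$. So for fixed $p$ there are $O(Xp^{-k/\deg h}+1)$ such $m\le X$.

Let $c_0$ be the exponent in Theorem 1.2. We conclude that $\mathfrak S(m)\ge T^{-c_0/2}$ for all but $O(X^{1-c})$ of the locally represented $m$ in our range. If such an $m$ has $R_K(m)=0$, it contributes $\gg T^{n-d-c_0/2}$ to the sum in Theorem 1.2. There are therefore $O(T^{d-c_0/2})$ of them. ∎

### Proof of Corollary 1.5

Suppose that there are smooth points over $\mathbb R$ and over every $\mathbb Q_p$. Let $\Sigma$ be a finite set of primes, and let smooth points $(x_v,y_v)$ be given for $v\in\Sigma\cup\{\infty\}$. By (4), we may enlarge $\Sigma$ so that $\prod_{p\notin\Sigma}\sigma_p(m)\ge1/2$ for all $m$, for both $F$ and $G$.

The locus $F=G=0$ has codimension one in the hypersurface. So we may perturb the given points to arrange that $m_v:=F(x_v)=G(y_v)\ne0$. We scale the $p$-adic points to be integral.

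Let $W$ be a product of high powers of the primes in $\Sigma$. Choose integer vectors $a,b$ with $(a,b)\equiv(x_p,y_p)\pmod{W\mathbb Z_p}$ for every $p\in\Sigma$. The polynomials
$$\tilde F(x)=F(a+Wx),\qquad\tilde G(y)=G(b+Wy)$$
satisfy (H). Outside $\Sigma$ they have the same local densities as $F$ and $G$. For $p\in\Sigma$, each takes the value $m_p$ at a noncritical $p$-adic integral point. By (a), both singular series are $\gg1$ on some fixed arithmetic progression $\mathcal A$.

Apply Theorem 1.2 to $\tilde F$ and $\tilde G$, on the balls of radius $\varepsilon T$ about $Tx_\infty$ and $Ty_\infty$ respectively. By (b), there is an interval of length $\gg T^d$ about $W^dT^dm_\infty$ in which each polynomial represents all but $O(T^{d-c})$ elements of $\mathcal A$, using points of its ball.

For large $T$, some nonzero integer is therefore represented by both. This gives a smooth rational point $(a+Wx:b+Wy)$. It is as close as we wish to the given local points, provided that the exponents in $W$ are large, $\varepsilon$ is small and $T$ is large. ∎
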